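# Deterministic Approximate Near Neighbors at the Optimal Hashing Exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ahle (2017) gave a Las Vegas data structure for $c$-approximate near neighbor search in Hamming space with expected query time $dn^{1/c+o(1)}$, and asked for a fully deterministic one. Wei (2019) improved the Las Vegas exponent to $1/(2c-1)$. We attain this exponent with no randomness: the preprocessing is deterministic, and the query bound holds in the worst case for every query. We attain the whole optimal hashing trade-off in Hamming space and in $\ell_p$ for $1\le p\le2$. For $d=n^{o(1)}$, the preprocessing time also matches the randomized bound, and the structure is fully dynamic. We also give a deterministic $(1+\varepsilon)$-approximate structure with polynomial preprocessing and query time $O(d\log^2(nd))$, improving the factor $3+\varepsilon$ of Indyk (2000).

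## 1. Introduction

In the $(c,r)$-approximate near neighbor problem, $(c,r)$-ANN, we preprocess a set $P$ of $n$ points. Given a query $q$ within distance $r$ of some $p^*\in P$, we must return a point of $P$ within distance $cr$ of $q$.

Call a pair $\rho_q,\rho_u\ge0$ *admissible* for $c$ if

$$c^2\sqrt{\rho_q}+(c^2-1)\sqrt{\rho_u}\ \ge\ \sqrt{2c^2-1}.\tag{1}$$

The balanced choice is $\rho_q=\rho_u=1/(2c^2-1)$. Hamming distance is squared Euclidean distance, so every Euclidean result holds in Hamming space with $c$ in place of $c^2$.

### 1.1 Previous results

**Monte Carlo.** Andoni, Laarhoven, Razenshteyn and Waingarten [ALRW17], extending [AR15], achieve query exponent $\rho_q$ and space exponent $1+\rho_u$ in $\ell_2$ for every admissible pair. They prove that (1) is optimal in a model that captures hashing-based methods. Outside that model, McCauley [McC24] improves the near-linear-space end by function inversion.

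**Las Vegas.** These structures never err, but their time bounds hold in expectation for a query chosen independently of the random bits. In Hamming space, Pagh [Pag16] obtained exponent about $1.38/c$, and Ahle [Ahl17] obtained $1/c$. Wei [Wei19] obtained all of (1), also for $\ell_p$ with $1\le p\le 2$.

**Correct for all queries.** Independent repetition gives a structure that, with high probability, answers every query correctly [KOR00, AHKO26]. Its construction is randomized and can fail. The survey [AIR18, §3] notes that no deterministic polynomial-time construction is known.

**Deterministic.** Indyk [Ind00] achieves approximation $3+\varepsilon$ in Hamming space, with space $dn^{(1/\varepsilon)^{O(1)}}$ and query time polynomial in $d\log n$. Krauthgamer, Petruschka and Petruschka [KPP26] recently gave space-efficient deterministic structures. In $\ell_1$ and $\ell_2$ these use Indyk's reduction, which loses a constant factor in the approximation. Alman, Chan and Williams [ACW20] give a deterministic $(1+\varepsilon)$-approximation for the offline problem.

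To our knowledge, no deterministic structure with polynomial preprocessing and strongly sublinear query time was known in general dimension for any $c<3$. Finding a deterministic structure is the first open problem of [Ahl17].

### 1.2 New results

We use the real RAM, with the floor function used only for rounding to grids. "Deterministic" applies to preprocessing, queries and updates. Constants may depend on $c,\rho_q,\rho_u,\varepsilon$, and $\tilde O$ hides powers of $\log(nd)$. We assume $n,d\ge2$.

**Theorem 1.** *Fix $c>1$, an admissible pair, and $\varepsilon>0$. There are a constant $C$ and a deterministic structure for $(c,r)$-ANN in $\ell_2^d$ with*

- *preprocessing time and space $O(d^Cn^{1+\rho_u+\varepsilon})$;*
- *worst-case query time $O(d^Cn^{\rho_q+\varepsilon})$;*
- *amortized insertion and deletion time $O(d^Cn^{\rho_u+\varepsilon})$, where $n$ bounds the size of the set.*

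**Theorem 2.** *Under the same hypotheses, there is a static deterministic structure with worst-case query time $\tilde O(dn^{\rho_q+\varepsilon})$, size $\tilde O(dn^{1+\rho_u+\varepsilon})$, and preprocessing time $\tilde O(dn^{1+\rho_u+\varepsilon}+d^2n^2)$.*

**Theorem 3.** *For every fixed $c>1$, there is a deterministic structure for $(c,r)$-ANN in $\ell_2^d$ with preprocessing time $(nd)^{O(1)}$ and worst-case query time $O(d\log^2(nd))$.*

Section 6 extends these theorems to $\ell_p$ and replaces $\varepsilon$ by $o(1)$. In Hamming space the comparison is as follows, ignoring arbitrarily small terms in the exponents.

| Source | Guarantee | Approximation | Query exponent | Space exponent |
|---|---|---|---|---|
| [Ahl17] | Las Vegas | any $c>1$ | $1/c$ | $1+1/c$ |
| [Wei19] | Las Vegas | any $c>1$ | $1/(2c-1)$ | $1+1/(2c-1)$ |
| **Theorems 1, 2** | **deterministic** | any $c>1$ | $1/(2c-1)$ | $1+1/(2c-1)$ |
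| [Ind00] | deterministic | any $c>3$ | $0$ | $O(1)$ |
| **Theorem 3** | deterministic | **any $c>1$** | $0$ | $O(1)$ |

We do not lower the randomized exponents, and our constants are very large. The term $d^2n^2$ in Theorem 2 has no counterpart in Wei's randomized preprocessing.

### 1.3 Ideas and credit

The usual analysis of hashing bounds the number of far points that collide with a query. It is unclear how to certify such a bound for all queries. We instead make *every bucket* small, which is a property of the data alone. There are three main steps.

1. We split any point set into a few clusters and many small groups of mutually separated points (Section 2). This adapts discrepancy halving [CM96] and kernel coresets [Phi13].
2. We combine constant-size filters whose seeds are shifts $h+\sigma_1,h+\sigma_2,\dots$ of one seed $h$ (Section 3). For *every* choice of shifts, enumerating $h$ covers all near pairs. We are therefore free to choose the shifts, by conditional expectations, to make all buckets small. Products of small filters appear in [Ahl17, Wei19]. Our base filters come from [DIIM04] and [BDGL16, ALRW17].
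3. We give a deterministic dimension reduction that loses only a factor $1+\varepsilon$ (Section 5). As in [Ind00], it uses many projections that preserve distances within $P$. The new observation is that their false positives reveal a component of the query that is nearly orthogonal to all relevant data points. We subtract that component and repeat. A different iterative treatment of queries appears in the randomized terminal embeddings of [CN21].

The tree in Section 4 alternates between recentering clusters and filtering, following [AR15, ALRW17].

We scale so that $r=1$, and write $|x|$ for the Euclidean norm. All our structures check the distance of a point before returning it.

## 2. Pivots and separated groups

**Lemma 4.** *Fix $\delta\in(0,1)$. Let $S\subset\mathbb R^d$ have $N\le n$ points, let $\Delta>0$, and let $B\ge2$ be an integer. In deterministic time $Nd(B\log n)^{O(1)}$ one can compute:*

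- *at most $(B\log n)^{O(1)}$ points of $S$, called pivots;*
- *a partition of $S^\circ=\{x\in S:\ |x-z|^2>(1+\delta)\Delta^2\text{ for all pivots }z\}$ into at most $3N/B$ groups. Each group has at most $B$ points, at pairwise distances greater than $\Delta$.*

*The exponents depend only on $\delta$.*

*Proof.* Let $\kappa$ be the least integer with $(1+\delta/2)^\kappa\ge2B$. Put $\lambda=2^{-\kappa}/(2B)$, so that $1/\lambda=B^{O(1)}$. The kernel

$$\Gamma(x,y)=\Bigl(1+\frac{|x-y|^2}{\Delta^2}\Bigr)^{-\kappa}=\frac1{(\kappa-1)!}\int_0^\infty t^{\kappa-1}e^{-t}e^{-t|x-y|^2/\Delta^2}\,dt$$

is a mixture of Gaussian kernels. Hence $\Gamma(x,y)=\langle\phi(x),\phi(y)\rangle$ for unit vectors $\phi(x)$ in a Hilbert space. For a multiset $X$, let $\phi(X)$ be the mean of $\phi$ over $X$.

Let $s$ be the least multiple of $B$ with $s\ge2(\log_2n)^2/\lambda^2$. If $N\le s$, make every point a pivot. Otherwise, repeat some points to get a multiset of size $s2^j<2N$, where $j\le\log_2 n$.

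*Halving.* Suppose $|X|$ is a multiple of $2s$. Cut $X$ into chunks of size $2s$, and each chunk into pairs $(x_i,y_i)$. Within a chunk, choose signs $e_i$ in turn so that $e_i(\phi(x_i)-\phi(y_i))$ has nonpositive inner product with the sum of the earlier terms. This takes $O(s^2)$ kernel evaluations and gives

$$\Bigl\|\sum_{i=1}^s e_i(\phi(x_i)-\phi(y_i))\Bigr\|^2\le2s.$$

Split each pair between two halves $X^+$ and $X^-$ according to its sign. Then $\|\phi(X^\pm)-\phi(X)\|\le\frac12\sqrt{2/s}$.

Recurse on *both* halves for $j$ levels. We obtain parts $X_1,\dots,X_{2^j}$ of size $s$ with

$$\|\phi(X_i)-\phi(X_1)\|\le j\sqrt{2/s}\le\lambda.$$

The pivots are the points of $X_1$.

*Grouping.* Let $x\in S^\circ$. Then $\langle\phi(x),\phi(X_1)\rangle\le(2+\delta)^{-\kappa}\le\lambda$. So for every $i$,

$$\langle\phi(x),\phi(X_i)\rangle\le2\lambda=2^{-\kappa}/B.$$

The kernel is positive, and is at least $2^{-\kappa}$ at distance at most $\Delta$. Hence at most $s/B$ elements of $X_i$ are within distance $\Delta$ of $x$, counting $x$ itself if it is present.

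Keep one copy of each point of $S^\circ$. Within each part, join two kept points if their distance is at most $\Delta$. This graph has degree at most $s/B-1$, so greedy coloring uses at most $s/B$ colors. There are at most $2N/B$ color classes over all parts. Cutting them into pieces of size at most $B$ adds at most $N/B$ pieces. ∎

## 3. Filters with uniformly small buckets

Suppose some pairs of points are designated *near*, and some $k$-sets of points are designated *separated*. A **filter family** with constant parameters $k\ge2$, $u,v\ge1$ and $0<\theta<1/4$ consists of maps $U_\omega,Q_\omega$ from points to finite sets of labels. The seed $\omega$ ranges over $\mathbb Z_m$ with $m=d^{O(1)}$, and the maps are computable in time $d^{O(1)}$. For uniform $\omega$ we require:

- **(F1)** $|U_\omega(x)|\le u$ and $|Q_\omega(y)|\le v$ always.
- **(F2)** If $(x,y)$ is near, then $\Pr[U_\omega(x)\cap Q_\omega(y)\ne\emptyset]\ge1/2$.
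- **(F3)** If $Z$ is separated, then $\Pr[\bigcap_{x\in Z}U_\omega(x)\ne\emptyset]\le\theta$.

In the event in (F3), we say that $Z$ *collides* under $\omega$. The *exponents* of the family are

$$\xi_u=\frac{k\ln(4u)}{\ln(1/(4\theta))},\qquad \xi_q=\frac{k\ln(4v)}{\ln(1/(4\theta))}.$$

Any finite seed set can be identified with $\mathbb Z_m$ by numbering it.

### 3.1 Derandomization by shifts

**Lemma 5.** *Fix a filter family. Suppose at most $N\le n$ points are partitioned into at most $3N/B$ groups of size at most $B$, and every $k$-subset of a group is separated. In deterministic time $N(dB\log n)^{O(1)}$ one can build subsets of the points, called buckets, such that:*

1. *Every bucket has at most $3kN/B$ points.*
2. *Every point lies in at most $d^{O(1)}B^{\xi_u}$ buckets.*
3. *Given any $y$, one can list at most $d^{O(1)}B^{\xi_q}$ buckets, in time $(dB\log n)^{O(1)}$, whose union contains every point $x$ for which $(x,y)$ is near.*

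*The exponents in the $O(1)$ terms depend only on the family.*

*Proof.* Put $\ell=\lceil\ln(mB^k)/\ln(1/(4\theta))\rceil$. We will choose shifts $\sigma_1,\dots,\sigma_{2\ell}\in\mathbb Z_m$.

A *key* is a triple $(h,J,(\lambda_j)_{j\in J})$, where $h\in\mathbb Z_m$, the set $J\subset[2\ell]$ has size $\ell$, and the $\lambda_j$ are labels. Its bucket contains the points $x$ with $\lambda_j\in U_{h+\sigma_j}(x)$ for all $j\in J$. A query $y$ lists the keys with $\lambda_j\in Q_{h+\sigma_j}(y)$ for all $j\in J$. Nonempty buckets are stored in an array sorted by key.

A point has at most

$$m(4u)^\ell\le4um\,(mB^k)^{\xi_u/k}=d^{O(1)}B^{\xi_u}$$

keys. The same calculation applies to queries.

*Covering.* Fix any shifts and any near pair $(x,y)$. For uniform $h$, each $h+\sigma_j$ is uniform. By (F2), the expected number of $j$ with $U_{h+\sigma_j}(x)\cap Q_{h+\sigma_j}(y)\neq\emptyset$ is at least $\ell$. Some $h$ therefore has at least $\ell$ such indices, so $x$ and $y$ share a key. This proves items 2 and 3 for all shifts.

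*Choosing the shifts.* Let $\mathcal Z$ be the collection of $k$-subsets of groups, so $|\mathcal Z|\le NB^{k-1}$. Let $c_i(h,Z)$ count the $j\le i$ for which $Z$ collides under $h+\sigma_j$. Define

$$\Phi_i=\sum_{h\in\mathbb Z_m}\sum_{Z\in\mathcal Z}\theta^{-c_i(h,Z)}.$$

For uniform $\sigma_{i+1}$, (F3) shows that each term grows in expectation by a factor of at most $1+\theta\cdot\theta^{-1}=2$. Try all $m$ values of $\sigma_{i+1}$, and take one with $\Phi_{i+1}\le2\Phi_i$. In the end, the number of pairs $(h,Z)$ with $c_{2\ell}(h,Z)\ge\ell$ is at most

$$\theta^\ell\Phi_{2\ell}\le(4\theta)^\ell mNB^{k-1}\le N/B.$$

Consider a bucket with $n_G$ points from group $G$. Each $k$-subset of those points collides at all $\ell$ indices of the key. Hence $\sum_G\binom{n_G}k\le N/B$. Since $n_G\le k-1+\binom{n_G}{k}$, the bucket has at most $(k-1)3N/B+N/B\le 3kN/B$ points.

Choosing the shifts takes time $\ell m^2|\mathcal Z|d^{O(1)}$, which is within the stated bound. ∎

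### 3.2 Two filter families

We use the following form of the Berry–Esseen theorem [Ben03]. Let $X_1,\dots,X_I$ be i.i.d. in $\mathbb R^2$, with mean zero and identity covariance. On every convex set, the law of $I^{-1/2}\sum X_i$ differs from the standard Gaussian law by $O(\mathbb E|X_1|^3/\sqrt I)$, with an absolute constant.

**Lemma 6.** *For fixed $\nu>0$, one can construct in time $d^{O(1)}$ a list $\mathcal G_\nu$ of vectors in $\mathbb R^d$ with the following property. Let $g$ be uniform in the list, and let $\gamma$ be a standard Gaussian vector. For all $x,y$, we have $\mathbb E\langle g,x\rangle^2=|x|^2$, and the laws of $(\langle g,x\rangle,\langle g,y\rangle)$ and $(\langle\gamma,x\rangle,\langle\gamma,y\rangle)$ differ by at most $\nu$ on every convex set.*

*Proof.* Take a list of $O(d^4)$ vectors $f\in\{\pm1\}^d$ with unbiased, 4-wise independent coordinates. For example, evaluate each polynomial of degree at most 3 over $\mathbb F_{2^{\lceil\log_2d\rceil}}$ at $d$ points, and keep one bit of each value. Then $\mathbb E ff^{\mathsf T}$ is the identity, and $\mathbb E\langle f,e\rangle^4\le3$ for every unit vector $e$.

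Let $\mathcal G_\nu$ list all sums $I^{-1/2}(f_1+\dots+f_I)$. Choose orthonormal $e_1,e_2$ whose span contains $x$ and $y$. The vector $X=(\langle f,e_1\rangle,\langle f,e_2\rangle)$ has mean zero, identity covariance and $\mathbb E|X|^4\le12$. Linear preimages of convex sets are convex, so Berry–Esseen gives the claim with $I=O(\nu^{-2})$. ∎

**Lemma 7 (coarse filters).** *For every $\varepsilon>0$ there are a constant $\Lambda$ and a filter family on $\mathbb R^d$ with $k=2$ and $\xi_u,\xi_q\le\varepsilon$. Here near means distance at most $1$, and separated means distance greater than $\Lambda$.*

*Proof.* Take $u=v=1$, and take $\theta$ small enough that both exponents are at most $\varepsilon$. Put $\Lambda=16/\theta$. A seed is a pair $(g,s)\in\mathcal G_{\theta/2}\times\{0,\dots,7\}$. Both maps send $x$ to the single label $\lfloor(\langle g,x\rangle+s)/8\rfloor$.

For a near pair, Chebyshev's inequality gives $|\langle g,x-y\rangle|\le2$ with probability at least $3/4$. In that case at most two values of $s$ give different labels. So the labels agree with probability at least $9/16$.

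A separated pair collides only if $|\langle g,x-y\rangle|<8$. By Lemma 6, this has probability at most $8/\Lambda+\theta/2=\theta$. ∎

**Lemma 8 (spherical filters).** *Let $\alpha,\beta>0$ satisfy $\alpha^2+\beta^2=1$, and let $a\ge0$ and $\varepsilon>0$. For some $k$ there is a filter family on the unit sphere with*

$$\xi_u\le a^2+\varepsilon,\qquad\xi_q\le(\beta-\alpha a)^2+\varepsilon.$$

*Here near means $\langle x,y\rangle\ge\alpha$, and separated means that all pairwise inner products are at most $1/k^2$.*

*Proof.* Let $\tau(t)=\Pr[N(0,1)\ge t]$. For constants $k,t$ chosen below, put

$$\mu=\alpha+\beta a,\quad \pi_0=\tau(t)\tau(at),\quad T=\lceil4/\pi_0\rceil,\quad\nu=\min\{\pi_0/2,\ e^{-(k-1)t^2/2}\},$$

$$u=16T\tau(t),\qquad v=16T\tau(\mu t),\qquad\theta=2Te^{-(k-1)t^2/2}.$$

A seed is a tuple $(g_1,\dots,g_T)\in\mathcal G_\nu^T$. Define

$$U(x)=\{i:\langle g_i,x\rangle\ge t\},\qquad Q(y)=\{i:\langle g_i,y\rangle\ge\mu t\}.$$

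Replace $U(x)$ by the empty set if it has more than $u$ elements, and likewise $Q(y)$ if it has more than $v$. This gives (F1).

For (F2), let $Z_1,Z_2$ be independent standard normals. If $Z_1\ge t$ and $Z_2\ge at$, then $\alpha Z_1+\beta Z_2\ge\mu t$. Thus

$$\Pr[\langle\gamma,x\rangle\ge t,\ \langle\gamma,y\rangle\ge\mu t]\ge\pi_0$$

when $\langle x,y\rangle=\alpha$. This probability is nondecreasing in the correlation, by Slepian's inequality [Sle62], so the bound holds for every near pair. In particular $\pi_0\le\min\{\tau(t),\tau(\mu t)\}$, and so $u,v\ge1$.

By Lemma 6, the untruncated sets of a near pair are disjoint with probability at most $(1-\pi_0/2)^T\le e^{-2}$. Their expected sizes are at most $u/8$ and $v/8$, so each is truncated with probability at most $1/8$. Since $e^{-2}+1/4<1/2$, (F2) follows.

For (F3), let $z$ be the sum of a separated $k$-set. Then $|z|^2\le k+1$. A common label $i$ forces $\langle g_i,z\rangle\ge kt$. For each $i$, this has probability at most

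$$e^{-k^2t^2/(2(k+1))}+\nu\le2e^{-(k-1)t^2/2}.$$

A union bound gives (F3).

Finally, let $t\to\infty$. For fixed $s\ge0$ we have $\ln\tau(st)=-(s^2+o(1))t^2/2$. After division by $t^2/2$, the quantities $\ln u$, $\ln v$ and $\ln(1/\theta)$ therefore tend to

$$a^2,\qquad1+a^2-\mu^2=(\beta-\alpha a)^2,\qquad k-2-a^2.$$

So $\xi_u$ and $\xi_q$ tend to $a^2$ and $(\beta-\alpha a)^2$, each multiplied by $k/(k-2-a^2)$. Choose $k$ large, and then $t$ large. ∎

## 4. Proof of Theorem 1

### 4.1 Parameters

Put $\alpha_0=1-1/c^2$ and $\beta_0=\sqrt{1-\alpha_0^2}=\sqrt{2c^2-1}/c^2$. Condition (1) says that $\sqrt{\rho_q}+\alpha_0\sqrt{\rho_u}\ge\beta_0$. Hence $a=\min\{\sqrt{\rho_u},\beta_0/\alpha_0\}$ satisfies $a^2\le\rho_u$ and $(\beta_0-\alpha_0a)^2\le\rho_q$.

Apply Lemma 8 with $\alpha\in(0,\alpha_0)$ close enough to $\alpha_0$. We get a spherical family, with some parameter $k$, for which

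$$\xi_u\le\rho_u+\varepsilon,\qquad\xi_q\le\rho_q+\varepsilon.\tag{2}$$

Lemma 7 gives a coarse family, with constant $\Lambda$, that also satisfies (2).

Since $1/(1-\alpha)<c^2$, we can choose an integer $w\ge4k^2$ such that $\delta=1/w$ satisfies

$$\frac{(1-\delta)c^2}{1+2\sqrt\delta}\ge\frac1{1-\alpha}.\tag{3}$$

Put $\chi=1-\delta^2/2$, so that $\chi^2\ge1-\delta^2\ge1-\delta$. Let $K$ be a large integer constant, chosen last, and put

$$B=\max\{\lceil n^{1/K}\rceil,(3w)^K\}.$$

### 4.2 The tree

Each node holds a nonempty set $S\subseteq P$. Write $N=|S|$. A *ball node* also holds a center $o$ and a radius $R$, with $|p-o|\le R$ for all $p\in S$. The other nodes are *free*. The root is free and holds $P$.

A node is a leaf if $N\le B$, or if it is a ball node with $R\le(c-1)/2$. Other nodes have children of two kinds, *cluster children* and *small children*.

**Free nodes.** Apply Lemma 4 with $\Delta=\Lambda$. Assign each point outside $S^\circ$ to one pivot within distance $2\Lambda$. The points assigned to a pivot $z$ form a cluster child, with center $z$ and radius $2\Lambda$.

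Apply Lemma 5 to the groups, using the coarse family. Each bucket becomes a small child, which is free.

**Ball nodes.** Write $x_p=(p-o)/R$. The points with $|x_p|^2\le1-\delta$ form a cluster child, with center $o$ and radius $\chi R$.

Apply Lemma 4 to the remaining points, with $\Delta^2=(2-6\delta)R^2$. Each remaining point $p$ that is not in a group can be assigned to one pivot $z$ with

$$|x_p-x_z|^2\le(1+\delta)(2-6\delta)\le2-4\delta.$$

Both squared norms exceed $1-\delta$, so $\langle x_p,x_z\rangle\ge\delta$. It follows that

$$|x_p-\delta x_z|^2\le1-2\delta^2+\delta^2\le\chi^2.$$

The points assigned to $z$ form a cluster child, with center $o+\delta(z-o)$ and radius $\chi R$.

Distinct points $p,p'$ in one group satisfy

$$\langle x_p,x_{p'}\rangle\le3\delta.\tag{4}$$

Their directions $x_p/|x_p|$ thus have inner product at most $3\delta/(1-\delta)\le4\delta\le1/k^2$.

Call the node *rich* if some group has at least $w$ points.

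- If the node is rich, apply Lemma 5 to the directions, using the spherical family. Each bucket becomes a small child with the same ball.
- Otherwise the groups contain at most $3wN/B$ points in total. These points form a single small child with the same ball, called the *remainder*.

At every node the cluster children are disjoint, and every small child has at most $3wN/B$ points.

### 4.3 Queries and correctness

To *test* a point is to return it if it is within distance $c$ of $q$. At a leaf with $N\le B$, test every point. At any other leaf, test one point.

At an internal node, visit all cluster children, and then proceed as follows.

- At a free node, visit the buckets that Lemma 5 lists for $q$.
- At a rich node, test $w$ points from one group. Then, if $q\ne o$, visit the buckets listed for $(q-o)/|q-o|$.
- At a ball node that is not rich, visit the remainder.

Suppose $|q-p^*|\le1$. We claim that at every visited node containing $p^*$, either a test succeeds or some visited child contains $p^*$. The tree is finite (Section 4.4), so this proves correctness.

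The claim is clear at a leaf with $N\le B$. At any other leaf, all points are within distance $1+2R\le c$ of $q$. The claim is also clear if $p^*$ lies in a cluster child or in the remainder. At a free node, it follows from Lemma 5.

It remains to consider a rich node where $p^*$ lies in a group and all $w$ tests fail. Let $\bar x$ be the mean of $x_p$ over the tested points. By (4), $|\bar x|^2\le1/w+3\delta=4\delta$. Averaging $|q-p|^2$ over these points gives

$$c^2<|q-o|^2+R^2+2R\,|q-o|\,|\bar x|\le(1+2\sqrt\delta)\bigl(|q-o|^2+R^2\bigr).$$

Put $D=|q-o|^2+|p^*-o|^2$. Since $|p^*-o|^2>(1-\delta)R^2$, (3) gives $D\ge1/(1-\alpha)$. Hence

$$2\langle q-o,p^*-o\rangle\ge D-1\ge\alpha D\ge2\alpha\,|q-o|\,|p^*-o|.$$

As $\alpha D>0$, we have $q\ne o$, and the two directions form a near pair. By Lemma 5, a visited bucket contains $p^*$. This proves the claim.

### 4.4 Time and space

The first cluster edge on a path sets the radius to $2\Lambda$, and each later one multiplies it by $\chi$. So a path has at most $H$ cluster edges, for a constant $H$ that **does not depend on $K$**.

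A path has at most $K$ edges to small children, because after $K$ of them the size is at most $n(3w/B)^K\le(3w)^K\le B$.

By Lemmas 4 and 5, there is a constant $C_1$, also **independent of $K$**, for which the following hold up to constant factors.

- A node has at most $(B\log n)^{C_1}$ cluster children.
- Building a node costs $(dB\log n)^{C_1}$ per point.
- A query spends $(dB\log n)^{C_1}$ time at a node.
- A point lies in at most $F_u=d^{C_1}B^{\rho_u+\varepsilon}$ small children of a node.
- A query visits at most $F_q=d^{C_1}B^{\rho_q+\varepsilon}$ small children of a node.

Classify nodes by the sequence of edge kinds on their path from the root. There are at most $2^{H+K+1}=O(1)$ classes. In each class, a point lies in $O(F_u^K)$ nodes, and a query visits $O((B\log n)^{C_1H}F_q^K)$ nodes.

Since $B^K=O(n)$, the preprocessing time and space are at most

$$d^{O(1)}\,n^{1+\rho_u+\varepsilon}(B\log n)^{C_1},$$

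and the query time is at most

$$d^{O(1)}\,n^{\rho_q+\varepsilon}(B\log n)^{C_1(H+1)}.$$

Choose $K\ge2C_1(H+1)/\varepsilon$. The last factor in each bound is then $O(n^\varepsilon)$. Replacing $\varepsilon$ by $\varepsilon/2$ gives the static bounds.

### 4.5 Updates

Give each point pointers to its occurrences in leaves and groups. A deletion removes these occurrences. Centers, radii and filters stay fixed.

Each rich node keeps a list of its groups that still have at least $w$ points. When this list becomes empty, the node stops being rich, and we build its remainder on the surviving grouped points. There are at most $3wN/B$ of them, where $N$ is the size of the node when it was built.

The correctness proof is unchanged. A node gains at most one remainder, so the count in Section 4.4, with $F_u+1$ in place of $F_u$, covers all nodes ever built. Preprocessing together with any sequence of deletions therefore costs $d^{O(1)}n^{1+\rho_u+\varepsilon}$.

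For insertions, use the logarithmic method [BS80]. Keep $O(\log n)$ deletion-only structures with capacities that are powers of two, merge them as in a binary counter, and query all of them. Rebuild everything when half of the stored points have been deleted. This costs a further factor of $O(\log n)$, which is absorbed by decreasing $\varepsilon$. ∎

## 5. Deterministic dimension reduction for all queries

**Theorem 9.** *Fix $1<c_0<c$. Given $n$ points $P\subset\mathbb R^d$, one can deterministically compute, in time $\tilde O(d^2n^2)$, a collection of $O(d)$ instances of $c_0$-approximate near neighbor search and $O(ndb)$ words of auxiliary data. Each instance has $n$ points in dimension $b=O(\log(nd))$. Every $(c,1)$-ANN query on $P$ can then be answered deterministically with $O(1)$ queries to each instance and $O(d\log^2(nd))$ additional time.*

Let $\eta\le 1/2$ be a small constant with $1/\eta$ an integer, and put $\zeta=\eta^4$. In the error estimates below, the constants in $O(\cdot)$ depend only on $c_0$, and not on $\eta$. We write $\mathbb E_j$ for the average over $j\in[d]$. In the correctness analysis, $p^*\in P$ satisfies $|q-p^*|\le1$.

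### 5.1 Preprocessing

We use the deterministic Johnson–Lindenstrauss theorem of Engebretsen, Indyk and O'Donnell [EIO02]. Given $N$ vectors $v_i\in\mathbb R^d$ and a constant $\zeta>0$, it computes a matrix $A$ with $O(\log N)$ rows such that $|Av_i|^2=(1\pm\zeta)|v_i|^2$ for all $i$. It takes time $Nd\,(\log (Nd))^{O(1)}$.

Pad $d$ to a power of two. Let $D_j$ be the diagonal matrix formed from row $j$ of the $\pm1$ Walsh–Hadamard matrix. Apply the theorem to the standard basis vectors and to all vectors $D_j(p-p')$ with $p,p'\in P$. Put $A_j=AD_j$.

The columns of the Hadamard matrix are orthogonal, so $\mathbb E_jA_j^{\mathsf T}A_j$ is the diagonal part of $A^{\mathsf T}A$. Therefore

$$\mathbb E_j|A_jx|^2=(1\pm\zeta)|x|^2\qquad\text{for every }x\in\mathbb R^d,\tag{5}$$

$$|A_j(p-p')|^2=(1\pm\zeta)|p-p'|^2\qquad\text{for every $j$ and all }p,p'\in P.\tag{6}$$

Using $b$ fast Hadamard transforms, we can compute all the vectors $A_jx$ in total time $O(bd\log d)$. In the same time we can compute $\mathbb E_jA_j^{\mathsf T}y_j$ from given vectors $y_j\in\mathbb R^b$.

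Define the constants

$$\varrho=4(c_0+1),\quad L=8\varrho,\quad M_1=\frac{2Lc_0}{c_0-1},\quad M_2=\lceil M_1+2L\rceil,\quad M=2(M_1+c_0M_2).$$

Store $P$ and all the vectors $A_jp$. For each $j$ and each $s\in\{\eta,2\eta,\dots,M_2\}$, build a $(c_0,s)$-ANN structure on $A_jP$.

### 5.2 Finding an anchor

We first find a data point within distance $L$ of $p^*$. For each $j$, query $A_jP$ at $A_jq$ with radius 2. Let $p_j\in P$ be the answer, or an arbitrary data point if there is none.

By (5) and Markov's inequality, at least $2/3$ of the indices satisfy $|A_j(q-p^*)|\le2$. Call them *good*. A good index has $|A_j(p_j-p^*)|\le2c_0+2$, so $|A_1(p_j-p^*)|\le\varrho$ by (6).

Let $y$ be the coordinatewise median of the vectors $A_1p_j$. In each coordinate, at least half of these vectors differ from $A_1p^*$ by at least as much as $y$ does. So at least $1/6$ of all indices are good and have this property. Summing over coordinates gives $|y-A_1p^*|^2\le6\varrho^2$.

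Let $p_0$ be a candidate $p_j$ that minimizes $|A_1p_j-y|$. Comparing with a good candidate gives $|A_1p_0-y|\le4\varrho$. Hence $|A_1(p_0-p^*)|\le7\varrho$, and $|p_0-p^*|\le L$ by (6).

If $|q-p_0|>L+1$, there is no near neighbor, and we stop. Otherwise take $p_0$ as the origin, translating vectors as they are accessed. Now $0\in P$, $|p^*|\le L$ and $|q|\le L+1$.

Let $P_M=\{p\in P:|p|\le M\}$, which contains $p^*$. Polarizing (6) gives

$$|\langle A_jp,A_jp'\rangle-\langle p,p'\rangle|\le3\zeta M^2\qquad\text{for every $j$ and all }p,p'\in P_M.\tag{7}$$

### 5.3 One round

**Lemma 10.** *Given $z$ with $|z|\le L+1$, one can compute a constant-size multiset $W\subseteq P_M$ and a vector $g$ such that:*

1. *$|g|\le3M$;*
2. *$|\langle g,p\rangle|=O(\eta^2)$ for all $p\in P_M$;*
3. *$\mathbb E_{p\in W}|z-p|^2\le c_0^2|z-p^*|^2+2\langle z,g\rangle+O(\eta)$.*

*This takes at most one query to each instance and $O(bd\log d)$ additional time.*

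*Proof.* **Candidates.** For each $j$ we find $p_j\in P_M$ with

$$|A_j(z-p_j)|\le c_0\bigl(|A_j(z-p^*)|+\eta\bigr).\tag{8}$$

If $|A_jz|\ge M_1$, take $p_j=0$. This satisfies (8), because $|A_j(z-p^*)|\ge|A_jz|-2L\ge|A_jz|/c_0$.

Otherwise $|A_j(z-p^*)|\le M_2$. Query $A_jP$ at $A_jz$ with radii $\eta,2\eta,\dots,M_2$, and let $p_j$ be the first answer. (If there is none, no near neighbor exists, and we stop.) Then (8) holds. Also $|A_jp_j|\le M_1+c_0M_2$, so $p_j\in P_M$ by (6).

Squaring and averaging (8), and using (5), we get

$$\mathbb E_j|A_j(z-p_j)|^2\le c_0^2|z-p^*|^2+O(\eta).\tag{9}$$

**A few representatives.** Reading all candidates in $\mathbb R^d$ would take time $d^2$, so we select a few. The vectors $v_j=(A_1p_j,|A_1p_j|^2)\in\mathbb R^{b+1}$ have norm $O(1)$. Let $\bar v$ be their mean. Choose indices $j_1,\dots,j_{1/\zeta}$ in turn so that

$$\Bigl\langle v_{j_i}-\bar v,\ \sum_{i'<i}(v_{j_{i'}}-\bar v)\Bigr\rangle\le0.$$

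Such an index exists because this expression averages to zero over the possible values of $j_i$. The sum of the chosen deviations has squared norm $O(1/\zeta)$. So the mean of the chosen vectors is within $O(\sqrt\zeta)=O(\eta^2)$ of $\bar v$.

Let $W$ be the multiset of the corresponding points, and let $\tilde p$ be its mean. The vector $\tilde p-\mathbb E_jp_j$ is a linear combination of points of $P_M$ whose coefficients have total absolute value at most 2. By (7), $A_1$ changes its squared norm by $O(\zeta)$. Hence

$$|\tilde p-\mathbb E_jp_j|=O(\eta^2),\qquad\mathbb E_{p\in W}|p|^2=\mathbb E_j|p_j|^2\pm O(\eta^2),\tag{10}$$

where the second estimate uses the last coordinate of the $v_j$ and (7).

**The correction vector.** Put

$$g=\mathbb E_jA_j^{\mathsf T}A_jp_j-\tilde p.$$

For a unit vector $e$, Cauchy–Schwarz with (5) and (6) gives $\mathbb E_j\langle A_je,A_jp_j\rangle\le(1+\zeta)M$. As $|\tilde p|\le M$, item 1 follows.

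For $p\in P_M$, (7) and (10) give

$$\langle g,p\rangle=\mathbb E_j\langle A_jp_j,A_jp\rangle-\langle\tilde p,p\rangle=\pm O(\eta^2).$$

This is item 2.

Finally, expand the square and use (5), (7) and (10):

$$\begin{aligned}\mathbb E_j|A_j(z-p_j)|^2&=|z|^2-2\langle z,g+\tilde p\rangle+\mathbb E_{p\in W}|p|^2\pm O(\eta^2)\\&=\mathbb E_{p\in W}|z-p|^2-2\langle z,g\rangle\pm O(\eta^2).\end{aligned}$$

Together with (9), this gives item 3. ∎

### 5.4 Proof of Theorem 9

Put $G=3M$. Start with $z=q$, and repeat the following steps.

1. Compute $W$ and $g$ by Lemma 10.
2. If some $p\in W$ has $|q-p|\le c$, return it.
3. If $\langle z,g\rangle\le\eta$, report that there is no near neighbor.
4. Otherwise replace $z$ by $z-(\eta/G^2)g$.

Each update decreases $|z|^2$ by at least $2\eta^2/G^2-\eta^2/G^2=\eta^2/G^2$. So $|z|\le|q|\le L+1$ throughout, and there are $O(\eta^{-2})$ rounds. This does not use the existence of $p^*$, so the time bound holds for every query.

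By item 2 of Lemma 10, an update changes $\langle z,p\rangle$ by $O(\eta^3)$ for each $p\in P_M$. The total change is $O(\eta)$. Thus in every round, with $h=|q|^2-|z|^2\ge0$,

$$|q-p|^2=|z-p|^2+h\pm O(\eta)\qquad\text{for all }p\in P_M.\tag{11}$$

Suppose $p^*$ exists, and consider a round in which $\langle z,g\rangle\le\eta$. By (11) and item 3 of Lemma 10,

$$\begin{aligned}\mathbb E_{p\in W}|q-p|^2&\le c_0^2|z-p^*|^2+h+O(\eta)\\&\le c_0^2\bigl(|z-p^*|^2+h\bigr)+O(\eta)\\&\le c_0^2|q-p^*|^2+O(\eta).\end{aligned}$$

For $\eta$ small enough, this is at most $c^2$. So step 2 returns a point before step 3 is reached. ∎

### 5.5 Proofs of Theorems 2 and 3

*Proof of Theorem 2.* The pair $(\rho_q+\varepsilon/2,\rho_u+\varepsilon/2)$ satisfies (1) strictly, so it is admissible for some $c_0\in(1,c)$. Apply Theorem 9, and solve each instance by Theorem 1 with error $\varepsilon/2$. The factor $b^C$ is a power of $\log(nd)$. ∎

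*Proof of Theorem 3.* Apply Theorem 9 with $c_0=(1+c)/2$. Solve each instance by the grid table of [HIM12], as follows.

Scale the radius to 1, and tile $\mathbb R^b$ by cubes of side $(c_0-1)/\sqrt b$. For each cube that meets the unit ball around a data point, store one such data point. That point is within distance $c_0$ of the whole cube.

The cubes meeting one unit ball lie inside a ball of radius $c_0$. By volume there are $2^{O(b)}=(nd)^{O(1)}$ of them, and graph search enumerates them. A lookup in the sorted table takes time $O(\log^2(nd))$, and a query makes $O(d)$ lookups. ∎

## 6. Extensions

**Corollary 11.** *For fixed $p\in[1,2]$, Theorems 1–3 hold in $\ell_p^d$ with $c^p$ in place of $c^2$ in (1). The bounds gain a factor $d^{O(1)}$. In Theorem 2, the exponent of this factor is an absolute constant.*

Here we assume that $p$-th powers can be evaluated, as they are needed to compute distances.

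*Proof.* Take the $d+1$ grids of side $d+1$ with offsets $(i,\dots,i)$, for $0\le i\le d$. If $\|x-y\|_p\le1$, then each coordinate separates $x$ from $y$ in at most one grid. So some grid puts them in the same cell. We build a structure for each nonempty cell, and a query searches its $d+1$ cells.

Within a cell, measure coordinates from the corner and round them down to multiples of $\eta/d$, for a small constant $\eta$. Distances change by at most $\eta$, and each coordinate now lies in a set $Y$ of $O(d^2)$ values.

By Schoenberg's theorem [Sch38], there is a map $\psi:Y\to\mathbb R^{|Y|}$ with $|\psi(s)-\psi(t)|^2=|s-t|^p$. It is computed by factoring the Gram matrix with entries $\frac12(|s|^p+|t|^p-|s-t|^p)$.

Applying $\psi$ to each coordinate gives a Euclidean instance in dimension $O(d^3)$, with approximation factor $((c-\eta)/(1+\eta))^{p/2}$. As in the proof of Theorem 2, taking $\eta$ small absorbs the loss into $\varepsilon$. ∎

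**Replacing $\varepsilon$ by $o(1)$.** All constants in our constructions can be computed from $\varepsilon$ and the fixed parameters. We may therefore let $\varepsilon$ tend to zero sufficiently slowly.

For $d=n^{o(1)}$, Theorem 1 then gives preprocessing time $n^{1+\rho_u+o(1)}$, worst-case query time $n^{\rho_q+o(1)}$, and amortized update time $n^{\rho_u+o(1)}$.

For $d\le n^{O(1)}$, Theorem 2 gives a deterministic structure in Hamming space with worst-case query time $dn^{1/(2c-1)+o(1)}$ and size $dn^{1+1/(2c-1)+o(1)}$.
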